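\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}
\newtheorem*{rem*}{Remark}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathfrak L}
\newcommand{\EE}{\mathfrak E}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}

\title[The Virtual Golod--Shafarevich Conjecture]{Steinberg Relations and
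Counterexamples to the Virtual Golod--Shafarevich Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G_{K,S}$ be the Galois group of the maximal pro-$p$ extension of a number
field $K$ unramified outside a finite set $S$ of tame places. Boston's Virtual
Golod--Shafarevich Conjecture predicts that whenever this group is infinite,
the Golod--Shafarevich criterion applies to one of its open subgroups.

We disprove the conjecture for every prime $p$, already for $S=\emptyset$. We
construct infinite $p$-class field towers in which every intermediate field $L$
has $p$-class number at most $\exp(C\log^2[L:\QQ])$. No open subgroup of the
tower group is Golod--Shafarevich, even in the weighted sense, and all its
actions on the $p$-ary rooted tree have Hausdorff dimension zero. Ramified
counterexamples exist over every number field of large degree and class number
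prime to $p$. If $p$ is unramified in that field, they have the uniform
Fontaine--Mazur property.

\noindent\textbf{Keywords.} class field towers, Golod--Shafarevich groups,
Steinberg relations, tame Fontaine--Mazur Conjecture

\noindent\textbf{MSC2020} Primary: 11R37 Secondary: 11R29, 20E18, 20F40
\end{abstract}

\maketitle

\section*{Introduction}
Fix a prime $p$. A finite place $v$ of a number field $K$ is \emph{tame} if
$N(v)\equiv1\pmod p$. For a finite set $S$ of tame places, let $G_{K,S}$ be the
Galois group of the maximal pro-$p$ extension of $K$ unramified outside $S$.
Real places are required to stay real. If $T$ is a finite set of finite places
disjoint from $S$, then $G_{K,S}^T$ is the largest quotient in which $T$ splits
completely. We write $h_p(K)$ for the $p$-part of the class number, and $d(G)$,
$r(G)$ for the generator and relation ranks of a pro-$p$ group $G$.

According to the tame Fontaine--Mazur Conjecture \cite[Conj.~5a]{FM}, all
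$p$-adic representations of $G_{K,S}$ have finite image. One therefore cannot
hope to show that $G_{K,S}$ is infinite by means of geometry. Instead one
applies the criterion of Golod and Shafarevich \cite{GS} to this group or to an
open subgroup. A recent instance is the work of J.~Feuerpfeil \cite{Fe}, who
extends a Lie-theoretic method of J.~Labute \cite{La}. He produces infinite
groups $G_{K,S}$ with the \emph{uniform Fontaine--Mazur} (\emph{uFM})
\emph{property}, that is, without nontrivial uniform quotients, and he points
out in \cite[\S4.4]{Fe} how much the subject depends on this one criterion.
N.~Boston conjectured that the criterion is never wanting \cite{Bo07}; see
\cite{Bo05,Ha05} for background.

\begin{conj}[Virtual Golod--Shafarevich]
If $G_{K,S}$ is infinite, then it has an open subgroup $H$ with
$r(H)\le d(H)^2/4$.
\end{conj}

The conjecture would imply that $G_{K,S}$ is never an infinite $p$-adic analytic
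group, which is an open case of the Fontaine--Mazur Conjecture. It would also
force rapid growth of class groups in every infinite $p$-class field tower. This
growth was studied by F.~Hajir \cite{Ha97}, and J.~G\"artner \cite{Ga} proved
that the $p$-class numbers always tend to infinity. We show that they can do so
very slowly, and that the conjecture is false.

\begin{mainthm}[Section~\ref{ssec:towers}]\label{thm:A}
For every prime $p$ there are a totally real number field $K$ with infinite
$p$-class field tower and a constant $C$ such that every finite extension $L$ of
$K$ inside the tower satisfies
\[
h_p(L)\le \exp\big(C\log^2[L:\QQ]\big).
\]
Every open subgroup $H$ of $G_{K,\emptyset}$ satisfies $r(H)>d(H)^2/4$. More
generally, no quotient of $H$ is a Golod--Shafarevich group.
\end{mainthm}

We use the term \emph{Golod--Shafarevich group} in a broad sense. The depths of
the relations are taken into account and the generators may carry weights; see
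Definition~\ref{defn:GS}. If ramification is allowed, the base field can be
prescribed.

\begin{mainthm}[Section~\ref{ssec:infinite}]\label{thm:B}
Let $K$ be a number field of signature $(r_1,r_2)$ and $T$ a finite, possibly
empty, set of finite places. Assume that $p\nmid|\Cl(\OO_{K,T})|$ and
$r_1+r_2+|T|>10^{20}$. Then there are infinitely many finite sets $S$ of tame
places for which $G=G_{K,S}^T$ has the following properties.
\begin{enumerate}[(a)]
\item $G$ is infinite.
\item Subgroups $H$ of index $p^m$ satisfy $\log_p|H^{\rm ab}|\le C(m+1)^2$,
with $C$ depending only on $G$.
\item Every open subgroup $H$ satisfies $r(H)>d(H)^2/4$ and has no
Golod--Shafarevich quotient.
\item If $\zeta_{p^2}\notin K(\zeta_p)$, for instance if $p$ is unramified in
$K$, then $G$ has the uFM property.
\end{enumerate}
\end{mainthm}

The sets $S$ are cut out by Chebotarev conditions. Every number field, including
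$\QQ$, satisfies the hypothesis for a suitable $T$.

In \cite{Bo07} Boston also proposed a substitute for the missing $p$-adic
representations, namely actions on rooted trees whose image is large in the
sense of Hausdorff dimension. For our groups there is no such action.

\begin{mainthm}[Proposition~\ref{prop:trees}]\label{thm:C}
Let $G$ be an open subgroup of one of the groups constructed for
Theorems~\ref{thm:A} and~\ref{thm:B}. The permutation group $G^V$ induced on a
finite $G$-set $V$ satisfies $\log|G^V|=o(|V|)$. In particular, every continuous
action of $G$ on the $p$-ary rooted tree has Hausdorff dimension zero.
\end{mainthm}

\begin{rem*}
In any infinite $p$-class field tower, $h_p(L)\ge[L:K]^{1-\varepsilon}$ for
infinitely many $L$ (Remark~\ref{rem:sharp}). So the exponent $2$ in
Theorem~\ref{thm:A} cannot be lowered below $1$. Our groups are not $p$-adic
analytic, and the results are compatible with the Fontaine--Mazur Conjecture.
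The Virtual Golod--Shafarevich Conjecture remains open for $G_{\QQ,S}$.
\end{rem*}

\subsection*{Strategy}
The Chebotarev density theorem lets us prescribe the quadratic parts of almost
all relations of $G_{K,S}^T$. The higher terms remain unknown. We therefore need
quadratic relations which make a group small but infinite \emph{whatever the
higher terms are}. We take those of the elementary matrices $1+xE_{ij}$, where
$x$ runs through $g$ noncommuting variables.

These relations propagate to all degrees of the graded Lie algebra. This bounds
the abelianization of every open subgroup, and the unknown terms can only
improve the bound. To prove infinitude, we send the generators to the elementary
matrices themselves and absorb the unknown terms into the coefficient ring. This
costs $O(g^2)$ cubic and $O(g)$ quadratic relations in $g$ variables, so the
ring is still infinite. Thus the Golod--Shafarevich theorem does enter, but for
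a noncommutative coefficient ring and not for a Galois group.

Several ingredients have precedents. Section~\ref{sec:Koch} is a variant of
Koch's presentation \cite[Ch.~11]{Ko} and of the realization of linking numbers
in \cite{FHL,Fe}. Steinberg Lie algebras appear in \cite{KL}, and Steinberg
groups over free algebras were shown to be finitely presented in \cite{KM}.
Graded Lie algebras were used to control open subgroups in \cite{LS}.
Golod--Shafarevich groups were connected with Steinberg-type relations by
M.~Ershov and A.~Jaikin-Zapirain \cite{EJ}. In \cite{Er}, Ershov proves that a
group is infinite by mapping its group algebra to a Golod--Shafarevich algebra
over a larger field. The passage from bounded ramification to class field towers
follows F.~Hajir and C.~Maire \cite{HM}.

\subsection*{Structure of the paper}
Section~\ref{sec:Koch} contains the arithmetic input and
Section~\ref{sec:Lie} the Lie-theoretic estimates. Section~\ref{sec:groups}
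transfers these estimates to pro-$p$ groups. In Section~\ref{sec:main} we prove
infinitude and deduce the main theorems. One technical proof is deferred to
Appendix~\ref{sec:app}.

\section{The groups $G_{K,S}^T$ and Koch-type presentations}\label{sec:Koch}
In this section $p$ is any prime, and $K$ and $T$ satisfy
$p\nmid|\Cl(\OO_{K,T})|$. Put
\[
E=\OO_{K,T}^\times/\OO_{K,T}^{\times p},\qquad
n=\dim_{\FF_p}E\ge r_1+r_2+|T|-1 .
\]
Let $\UU_v=K_v^\times$ if $v$ is archimedean or lies in $T$, and
$\UU_v=\OO_v^\times$ otherwise. We write $\Gamma_K$ and $\Gamma_v$ for the
absolute Galois groups of $K$ and $K_v$. Subgroups of profinite groups are
closed, $\Phi(G)$ is the Frattini subgroup, and $[x,y]=xyx^{-1}y^{-1}$.

\subsection{Local relations}
For a tame place $v$, the maximal pro-$p$ quotient of $\Gamma_v$ is generated by
any generator $\tau$ of inertia and any Frobenius lift $\sigma$, with the single
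relation $[\sigma,\tau]=\tau^{N(v)-1}$. Borrowing a term from \cite{FHL}, we
call a set $S'$ of tame places outside $T$ a \emph{Koch set} if
$E\to\prod_{v\in S'}\UU_v/\UU_v^p$ is bijective. The following lemma is
essentially Koch's. We include a proof which covers $p=2$ and
$T\neq\emptyset$.

\begin{lem}\label{lem:Koch}
Let $S$ be a finite set of tame places outside $T$ containing a Koch set $S'$,
and let $G=G_{K,S}^T$.
\begin{enumerate}[(a)]
\item The reciprocity maps induce an isomorphism
$\prod_{w\in S\setminus S'}\UU_w/\UU_w^p\to G/\Phi(G)$.
\item Write $G=F/R$ with $F$ free pro-$p$ and $R\subseteq\Phi(F)$. For $v\in S$
let $\tau_v,\sigma_v\in F$ lift a generator of inertia and a Frobenius lift at
$v$. Then $R$ is normally generated by the elements
$\rho_v=[\sigma_v,\tau_v]\tau_v^{1-N(v)}$, $v\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $p\nmid|\Cl(\OO_{K,T})|$, class field theory identifies
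$\Hom(\Gamma_K,\FF_p)$ with the continuous homomorphisms
$\prod_v\UU_v\to\FF_p$ that vanish on $\OO_{K,T}^\times$. As $S'$ is a Koch set,
restriction gives an isomorphism
\begin{equation}\label{eq:cft}
\Hom(\Gamma_K,\FF_p)\xrightarrow{\ \sim\ }
\bigoplus_{v\notin S'}\Hom(\UU_v,\FF_p).
\end{equation}
A character factors through $G$ exactly when its components outside $S$ vanish.
This proves (a).

If (b) fails, there is a subgroup $R'\subset R$ of index $p$, normal in $F$,
which contains all $\rho_v$. Then $\widetilde G=F/R'$ is a nonsplit central
extension of $G$ by $\FF_p$. Each map $\Gamma_v\to G$ has a lift $\psi_v$ to
$\widetilde G$. For $v\in S$ this holds because $\rho_v\in R'$. We take $\psi_v$
trivial if $v$ is archimedean or in $T$, and unramified at the remaining places.
The map $H^2(\Gamma_K,\FF_p)\to\prod_vH^2(\Gamma_v,\FF_p)$ is injective, by
restriction to $K(\zeta_p)$ and the Brauer--Hasse--Noether theorem. Hence there
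is a global lift $\psi\colon\Gamma_K\to\widetilde G$.

Write $\psi|_{\Gamma_v}=\psi_v\chi_v$ with $\chi_v\in\Hom(\Gamma_v,\FF_p)$.
Almost all $\chi_v$ are unramified, as one sees in a finite quotient of
$\widetilde G$ into which $\FF_p$ injects. By \eqref{eq:cft} some global
character $\chi$ agrees with $\chi_v$ on $\UU_v$ for all $v\notin S$. Then
$\psi\chi^{-1}$ factors through $G$ and splits the extension, a contradiction.
\end{proof}

\subsection{Realization of quadratic relations}
Let $K_1=K(\zeta_p)$. Let $\zeta$ generate the group of $p$-power roots of unity
in $K_1$, and let $p^a$ be its order.

\begin{thm}\label{thm:realization}
Assume $n\ge1$. Let $d\ge1$, and let $\xi_i,\eta_i\in\FF_p^d$ be given for
$1\le i<n$. There are tame places $v_1,\dots,v_n$ and sets
$\mathcal P_1,\dots,\mathcal P_d$ of further tame places, each of positive
density, with the following property. For distinct $w_k\in\mathcal P_k$ and
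$S=\{v_1,\dots,v_n,w_1,\dots,w_d\}$, the group $G=G_{K,S}^T$ has a presentation
as in Lemma~\ref{lem:Koch}(b), with $F/\Phi(F)=\FF_p^d$, such that
\begin{enumerate}[(a)]
\item $\tau_{v_i}\equiv\xi_i$ and $\sigma_{v_i}\equiv\eta_i$ modulo $\Phi(F)$
for $i<n$;
\item $p^{a+1}\mid N(v_i)-1$ for $i<n$;
\item $G^{\rm ab}$ is killed by $p^a$.
\end{enumerate}
\end{thm}

\begin{proof}
A tame place $v$ splits completely in $K_1$. The choice of a place above it
gives a $p$-th power residue symbol $\lambda_v$, with values in
$\mu_p\cong\FF_p$, which identifies $\UU_v/\UU_v^p$ with $\FF_p$. We have
$\lambda_v(\zeta)=0$ if and only if $p^{a+1}\mid N(v)-1$. By Kummer theory and
the Chebotarev density theorem, any prescribed values on finitely many
independent elements of $K_1^\times/K_1^{\times p}$ are taken by $\lambda_v$ for
a set of $v$ of positive density, with a suitable place above each $v$. We
always avoid $T$ and the places chosen earlier.

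As $p\nmid[K_1:K]$, the space $E$ embeds in $K_1^\times/K_1^{\times p}$. Choose
units $\varepsilon_1,\dots,\varepsilon_n$ forming a basis of $E$. If the class
of $\zeta$ lies in $E$, let $\varepsilon_n$ represent it. We can then choose
$v_1,\dots,v_n$ with
\[
\lambda_{v_i}(\varepsilon_j)=\delta_{ij}\ \text{ for all }i,j,\qquad
\lambda_{v_i}(\zeta)=0\ \text{ for }i<n .
\]
They form a Koch set and satisfy (b).

Let $h\equiv1\pmod p$ be a multiple of $|\Cl(\OO_{K,T})|$. For $i<n$ let $\pi_i$
generate the $h$-th power of the prime ideal $v_i$ of $\OO_{K,T}$. After
multiplying by a unit we may assume $\lambda_{v_j}(\pi_i)=0$ for all $j\neq i$.
The elements $\zeta$ and $\varepsilon_i,\pi_i$ for $i<n$ are independent in
$K_1^\times/K_1^{\times p}$. Indeed, in any relation the valuations at the $v_i$
eliminate the $\pi_i$, and the symbols $\lambda_{v_i}$ then eliminate the
$\varepsilon_i$. Let $\mathcal P_k$ consist of the places $w$ for which one can
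arrange
\[
\lambda_w(\varepsilon_i)=-\xi_{i,k},\quad \lambda_w(\pi_i)=-\eta_{i,k}
\quad(i<n),\qquad \lambda_w(\zeta)=1 .
\]

Identify $G/\Phi(G)$ with $\FF_p^d$ by Lemma~\ref{lem:Koch}(a) and the symbols
$\lambda_{w_k}$. Both $\varepsilon_i$ and $\pi_i$ lie in $\UU_v$ for
$v\notin S$, and they are $p$-th powers at $v_j$ for $j\ne i$. By the
reciprocity law, the local reciprocity map at $v_i$ sends them to $\xi_i$ and
$\eta_i$ respectively. Modulo $p$-th powers, $\varepsilon_i$ generates
$\UU_{v_i}$ and $\pi_i$ is a uniformizer. This gives (a). Finally, $G^{\rm ab}$
is generated by the inertia groups at the $w_k$. Their orders divide
$N(w_k)-1$, which is not divisible by $p^{a+1}$. This gives (c).
\end{proof}

\section{Steinberg Lie algebras}\label{sec:Lie}
Let $X$ be a set of $g$ letters. Let $A=\FF_p\langle X\rangle$ be the free
associative algebra, graded by word length, and $A_+$ its augmentation ideal.
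Fix a colouring $c\colon\{1,\dots,15\}\to\ZZ/3$ with five indices of each
colour. A triple $(i,j,w)$ is \emph{admissible} if $i\ne j$ and $w$ is a
nonempty word with
\[
|w|\equiv c(j)-c(i)\pmod 3 .
\]
We write $e_{ij}(w)$ only for admissible triples. It should be thought of as the
matrix $wE_{ij}$.

\subsection{The relations}
\begin{defn}\label{defn:L}
Let $W$ be the $\FF_p$-vector space with basis $e_{ij}(x)$, where $x\in X$ and
$c(j)=c(i)+1$. It has dimension $75g$. The \emph{Steinberg pairs} in $W\times W$
are
\begin{align}
&\big(e_{ij}(x),\ e_{kl}(y)\big) &&\text{for } j\ne k,\ l\ne i,\tag{R1}\\
&\big(e_{ij}(x)+e_{ij'}(x),\ e_{jk}(y)-e_{j'k}(y)\big)
 &&\text{for } j\ne j'.\tag{R2}
\end{align}
Let $\LL=\bigoplus_{k\geq1}\LL_k$ be the graded Lie algebra generated by
$\LL_1=W$ with the relations $[\xi,\eta]=0$ for all Steinberg pairs
$(\xi,\eta)$.
\end{defn}

\begin{lem}\label{lem:Steinberg}
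There are elements $e_{ij}(w)\in\LL_{|w|}$ for all admissible triples, extending
the generators, such that
\begin{align}
[e_{ij}(u),e_{kl}(v)]&=0&&\text{if } j\ne k,\ l\ne i,\tag{S1}\\
[e_{ij}(u),e_{jk}(v)]&=e_{ik}(uv)&&\text{if } i\ne k.\tag{S2}
\end{align}
\end{lem}

\begin{proof}
We use induction on $N=|u|+|v|$. For $N=2$, (S1) is (R1). Given (R1), the
relations (R2) say that $[e_{ij}(x),e_{jk}(y)]$ does not depend on $j$, and we
call this element $e_{ik}(xy)$.

Let $N\ge3$. In (S1) we may assume by symmetry that $u=u'u''$ with both factors
nonempty. Choose $q\notin\{i,j,k,l\}$ of colour $c(i)+|u'|$. By induction
$e_{ij}(u)=[e_{iq}(u'),e_{qj}(u'')]$, and both entries commute with
$e_{kl}(v)$. This proves (S1).

Now fix an admissible triple $(i,k,w)$ with $|w|=N$. For a factorization $w=uv$
with $0<s=|u|<N$ and an index $j\notin\{i,k\}$ of colour $c(i)+s$, put
$b(s,j)=[e_{ij}(u),e_{jk}(v)]$. If $w=uvz$ with nonempty factors and $i,j,q,k$
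are distinct, then $e_{ij}(u)$ commutes with $e_{qk}(z)$. Hence
\[
[e_{ij}(u),[e_{jq}(v),e_{qk}(z)]]=[[e_{ij}(u),e_{jq}(v)],e_{qk}(z)] .
\]
So $b(s,j)=b(s',q)$ whenever $s\ne s'$ and $j\ne q$. There are at least two
values of $s$, and at least three indices for each. It follows first that
$b(s,j)$ is independent of $j$, and then that it is independent of $s$. We
define $e_{ik}(w)$ to be the common value.
\end{proof}

We extend $e_{ij}$ linearly in each admissible degree, and let $\EE$ be the span
of all $e_{ij}(w)$. For $x\in X$ put $h_{ij}(x,w)=[e_{ij}(x),e_{ji}(w)]$. Here
necessarily $|w|\equiv2\pmod3$, so $w$ can always be factored. This is the
purpose of the colouring. For $q\notin\{i,j\}$ of the appropriate colour, the
Jacobi identity applied to $e_{ji}(uv)=[e_{jq}(u),e_{qi}(v)]$ gives
\begin{equation}\label{eq:diag}
h_{ij}(x,uv)=[e_{iq}(xu),e_{qi}(v)]-[e_{jq}(u),e_{qj}(vx)] .
\end{equation}

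\begin{lem}\label{lem:span}
$\LL$ is spanned by $\EE$ and the elements $h_{ij}(x,w)$.
\end{lem}

\begin{proof}
This span contains $W$, and it contains $[W,\EE]$ by (S1) and (S2). It remains
to show that $[e_{kl}(y),h_{ij}(x,w)]\in\EE$. We first note that
\begin{equation}\label{eq:offdiag}
[e_{kl}(y),[e_{ij}(u),e_{ji}(v)]]\in\EE\qquad\text{if }\{k,l\}\ne\{i,j\}.
\end{equation}
Indeed, the bracket of $e_{kl}(y)$ with either inner entry is zero or, up to
sign, an element $e_{k'l'}(z)$ with an index outside $\{i,j\}$. Its bracket with
the other entry lies in $\EE$. If $\{k,l\}=\{i,j\}$, we apply
\eqref{eq:offdiag} to the two terms of \eqref{eq:diag}.
\end{proof}

\subsection{Subalgebras of finite codimension}
The next lemma is a linear version of the Schreier-type rewriting for
subsemigroups with finite complement, cf.\ \cite{Ru}. Products of subspaces
denote linear spans.

\begin{lem}\label{lem:assoc}
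If $V\subseteq A_+$ is a subalgebra of codimension $m$, then
$\dim A_+/V^2\le m+g(m+1)^2$.
\end{lem}

\begin{proof}
Write $A=N\oplus V$ with $1\in N$, so that $\dim N=m+1$. Let $Y$ be the
projection of $XN$ to $V$, and let $Z$ be the projection of $NY$ to $V$. Then
$\dim Z\le g(m+1)^2$. Since $XN\subseteq N+Y$, the space $\sum_{k\ge0}NY^k$ is a
left ideal. It contains $1$, so it equals $A$. Since $NY\subseteq N+Z$, we have
$NY^k\subseteq NY^{k-1}+Z+V^2$ for $k\ge1$. Hence $A=N+Z+V^2$.
\end{proof}

\begin{prop}\label{prop:Lie}
There is a constant $C_g$ such that every graded subalgebra $\hh\subseteq\LL$ of
codimension at most $m$ satisfies
\begin{enumerate}[(a)]
\item $\dim\LL/[\hh,\hh]\le C_g(m+1)^2$;
\item $\LL_k\subseteq\hh$ for all $k\ge4m+5$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For $k\ge1$ let $U_k$ consist of the $u\in A_k$ with $e_{ij}(u)\in\hh$ for
all pairs $(i,j)$ admissible in degree $k$. There are at most $75$ such pairs,
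so $U=\bigoplus U_k$ has codimension at most $75m$ in $A_+$. By (S2) it is a
subalgebra. Then
\[
V=\{u\in U: xu\in U\text{ and }ux\in U\text{ for all }x\in X\}
\]
is a graded subalgebra of codimension at most $75(2g+1)m$. For homogeneous
$u,v\in V$, the elements $e_{ij}(uv)$ and $h_{ij}(x,uv)$ lie in $[\hh,\hh]$
whenever they are defined, by (S2) and \eqref{eq:diag}. Lemma~\ref{lem:span}
gives $\dim\LL/[\hh,\hh]\le75(g+1)\dim A_+/V^2$, and we apply
Lemma~\ref{lem:assoc}.

(b) There are at most $m$ degrees $s$ with $\hh_s\ne\LL_s$. If $k\ge2m+2$, then
for some $0<s<k$ both $\LL_s$ and $\LL_{k-s}$ lie in $\hh$. By (S2),
$e_{ij}(w)\in\hh$ whenever $|w|\ge2m+2$. By \eqref{eq:diag},
$h_{ij}(x,w)\in\hh$ whenever $|w|\ge4m+4$.
\end{proof}

\section{Groups of Steinberg type}\label{sec:groups}
Let $\gamma_k(G)$ be the lower central series of a pro-$p$ group $G$, and let
$\gr G=\bigoplus_k\gamma_k(G)/\gamma_{k+1}(G)$ be the associated Lie ring.

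\begin{defn}
A finitely generated pro-$p$ group $G$ is of \emph{Steinberg type} if
$G^{\rm ab}$ is finite and, for some $g$, there is a surjection of graded Lie
algebras $\LL\to\gr G\otimes\FF_p$.
\end{defn}

This property passes to quotients. It restricts the relations of $G$ only modulo
$\gamma_2^p\gamma_3$, the subgroup called $P_3^*$ in \cite{Fe}.

\subsection{Open subgroups}
\begin{prop}\label{prop:open}
Let $G$ be of Steinberg type, with $G^{\rm ab}$ killed by $p^a$. Every subgroup
$H$ of index $p^m$ satisfies
\[
\log_p|H^{\rm ab}|\le aC_g(m+1)^2\qquad\text{and}\qquad
\gamma_{4m+5}(G)\subseteq H .
\]
\end{prop}

\begin{proof}
The Lie ring $\gr G$ is generated in degree one, so its graded pieces are finite
and killed by $p^a$. A subgroup $N$ of $G$, with the induced filtration, gives a
graded subring $\gr N\subseteq\gr G$ of index $[G:N]$. Let $\hh\subseteq\LL$ be
the preimage of the image of $\gr H$ in $\gr G\otimes\FF_p$. It has codimension
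at most $m$.

By Proposition~\ref{prop:Lie}(a), the abelian group $\gr G/[\gr H,\gr H]$ has
dimension at most $C_g(m+1)^2$ modulo $p$. It is killed by $p^a$. Since
$[\gr H,\gr H]\subseteq\gr[H,H]$, the first claim follows. By
Proposition~\ref{prop:Lie}(b) and Nakayama's lemma, $\gr_kH=\gr_kG$ for all
$k\ge4m+5$. This is the second claim.
\end{proof}

\subsection{Golod--Shafarevich presentations}
Consider a pro-$p$ presentation $\langle x_1,\dots,x_d\mid\mathcal R\rangle$ with
at most countably many nontrivial relators, and positive integer weights
$\omega(x_i)$. Give the variable $X_i$ degree $\omega(x_i)$. For an element $f$
of the free group, let $\omega(f)$ be the order of vanishing of $f-1$ under the
Magnus embedding $x_i\mapsto1+X_i$ into
$\FF_p\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$. Put
\[
P(t)=1-\sum_it^{\omega(x_i)}+\sum_{\rho\in\mathcal R}t^{\omega(\rho)} .
\]

\begin{defn}\label{defn:GS}
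A pro-$p$ group is \emph{Golod--Shafarevich} if, for some such presentation and
some $t_0\in(0,1)$, either $P(t_0)<0$, or $\mathcal R$ is finite and $P(t_0)=0$.
\end{defn}

\begin{prop}\label{prop:GS}
Suppose that all subgroups $H$ of index $p^m$ in a pro-$p$ group $G$ satisfy
$d(H)\le C(m+1)^2$, with $C$ independent of $m$. Then $G$ is not
Golod--Shafarevich.
\end{prop}

The case $P(t_0)<0$ is closely related to Jaikin-Zapirain's lower bound for
subgroup growth \cite[App.~B]{Er}. We also need the boundary case, in order to
exclude $r=d^2/4$. Both are proved in Appendix~\ref{sec:app}.

\begin{thm}\label{thm:notGS}
Let $H\neq1$ be an open subgroup of a group of Steinberg type. Then no quotient
of $H$ is Golod--Shafarevich, and $r(H)>d(H)^2/4$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:open}, every quotient of $H$ satisfies the hypothesis
of Proposition~\ref{prop:GS}. Since $H^{\rm ab}$ is finite, $r(H)\ge d(H)\ge1$.
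If $r(H)\le d(H)^2/4$, then $d(H)\ge4$, and a minimal presentation with all
weights $1$ has $P(2/d(H))\le0$. This contradicts the first statement.
\end{proof}

\subsection{Uniform quotients}
\begin{prop}\label{prop:uFM}
A group of Steinberg type whose abelianization is killed by $p$ has the uFM
property.
\end{prop}

\begin{proof}
Let $U$ be a uniform quotient. A nontrivial uniform pro-$2$ group maps onto
$\ZZ/4$, so we may assume that $p$ is odd. Since $\gr U$ is killed by $p$, the
lower central series of $U$ is its lower $p$-series. The $p$-th power map then
induces isomorphisms $\gr_kU\to\gr_{k+1}U$ compatible with the bracket
\cite[Ch.~4]{DDMS}. Identifying the graded pieces along these maps, we obtain a
Lie algebra $\mathfrak u$ of dimension $d(U)$ and a homomorphism
$\phi\colon\LL\to\mathfrak u$ with $\phi(\LL_k)=\mathfrak u$ for every $k$.

Take distinct indices $i,j,k,l$ of the same colour and words $u,v,w$ of length
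$3$. By (S1) and (S2), the operator
\[
D(z)=[[e_{ij}(u),z],e_{kl}(w)]
\]
kills every generator of $\LL$, because the two indices of a generator have
different colours. As $\phi(\LL_1)=\mathfrak u$, it follows that
$\phi\circ D=0$. In particular $\phi$ kills $D(e_{jk}(v))=e_{il}(uvw)$. So
$\phi$ vanishes on $\EE$ in degree $9$, and by (S2) also in degree $10$. But
$\LL_{10}\subseteq\EE$ by Lemma~\ref{lem:span}. Hence $\mathfrak u=0$ and $U=1$.
\end{proof}

\subsection{Actions on trees}
Let $V_k$ be the $k$-th level of the $p$-ary rooted tree. The \emph{Hausdorff
dimension} of an action of a pro-$p$ group $G$ on this tree is
$\liminf_k\frac{p-1}{p^k-1}\log_p|G^{V_k}|$.

\begin{prop}\label{prop:trees}
Let $G$ be an open subgroup of a group of Steinberg type and let
$\varepsilon>0$. Then $\log|G^V|=O(|V|^\varepsilon)$ for transitive finite
$G$-sets $V$, and $\log|G^V|=o(|V|)$ for arbitrary finite $G$-sets $V$.
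\end{prop}

\begin{proof}
By Proposition~\ref{prop:open} there is an integer $C$ such that every subgroup
$H$ of index $p^m$ in $G$ contains $\gamma_b(G)$, where $b=C(m+1)$. Let
$H\subset H_1$ with $[H_1:H]=p$. Let $N$ be the kernel of
$G^{G/H}\to G^{G/H_1}$. The character $H_1\to H_1/H\cong\FF_p$ and its
conjugates embed $N$, as a $G$-module, in $M=\FF_p[G/H_1]$. It is killed by
$I^b$, where $I$ is the augmentation ideal of $\FF_p[\![G]\!]$. Since $M$ is
self-dual, $\dim N\le\dim M/I^bM$.

Fix $j$ and consider the open normal subgroup $D_j=G\cap(1+I^j)$. Choose a chain
of subgroups from $H_1D_j$ down to $H_1$ with steps of index $p$. The steps are
generated by elements $y_1,\dots,y_\ell\in D_j$, with $\ell\le m$. Then $M$ is
spanned by the vectors
\[
y\,(y_1-1)^{e_1}\cdots(y_\ell-1)^{e_\ell}H_1 ,
\]
where $y$ runs through a transversal of $H_1D_j$ in $G$. Those with
$j\sum e_i\ge b$ lie in $I^bM$. Therefore
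\[
\dim N\le[G:D_j]\binom{m+\lfloor b/j\rfloor}{m},
\]
which is $O(p^{\varepsilon m})$ once $j$ is large in terms of $\varepsilon$ and
$C$. Summing along a chain from $H$ to $G$ proves the first claim.

For the second claim, let $\delta>0$. Every sufficiently large orbit $O$
satisfies $\log|G^O|\le\delta|O|$. Since $G$ is finitely generated, it acts on
all the smaller orbits through one fixed finite quotient. Hence
$\log|G^V|\le\delta|V|+O_\delta(1)$.
\end{proof}

\section{Infinite Galois groups of Steinberg type}\label{sec:main}
We use the Golod--Shafarevich theorem for complete algebras in the following
form \cite[Thm.~2.1]{Er}. Let $\mm$ be the maximal ideal of
$\widehat A=\FF_p\langle\!\langle X\rangle\!\rangle$, and let $B$ be the
quotient of $\widehat A$ by the closed ideal generated by finitely many elements
$f_i\in\mm^{n_i}$. If $1-|X|t_0+\sum_it_0^{n_i}<0$ for some $t_0\in(0,1)$, then
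\begin{equation}\label{eq:diverge}
\sum_k\dim(\mm^kB/\mm^{k+1}B)\,t_0^k=\infty .
\end{equation}

\subsection{Infinitude of some $G_{K,S}^T$}\label{ssec:infinite}
\begin{thm}\label{thm:infinite}
Let $K$ and $T$ be as in Theorem~\ref{thm:B}, and let $p^a$ be the number of
$p$-power roots of unity in $K(\zeta_p)$. There are infinitely many finite sets
$S$ of tame places such that
\begin{enumerate}[(a)]
\item $G=G_{K,S}^T$ is of Steinberg type and $G^{\rm ab}$ is killed by $p^a$;
\item the largest quotient $\overline G$ of $G$ in which all inertia groups have
order dividing $p^2$ is infinite.
\end{enumerate}
\end{thm}

\begin{proof}
We have $n\ge10^{20}$. Put $g=\lfloor\sqrt n/75\rfloor\ge10^8$ and $d=75g$, so
that $d^2\le n<(d+75)^2$. Identify $W$ with $\FF_p^d$. Since
$\dim\bigwedge^2W\le n-1$, we can choose Steinberg pairs $(\xi_i,\eta_i)$,
$1\le i<n$, with repetitions allowed, such that the relations
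$[\xi_i,\eta_i]=0$ already define $\LL$. Let $S$ be any of the sets which
Theorem~\ref{thm:realization} provides for these pairs.

(a) The group $G^{\rm ab}$ is killed by $p^a$, and $p^{a+1}\mid N(v_i)-1$ for
$i<n$. So in $G$ we have
\[
[\sigma_{v_i},\tau_{v_i}]=\tau_{v_i}^{N(v_i)-1}\in\gamma_2(G)^p .
\]
Thus $[\xi_i,\eta_i]=0$ in $\gr G\otimes\FF_p$. This Lie algebra is generated by
$G/\Phi(G)=W$, so it is a quotient of $\LL$.

(b) The group $\overline G$ is the quotient of $F$ by the relators $\rho_v$ and
$\tau_v^{p^2}$ for $v\in S$. Their number is $2(n+d)\le3d^2$. Choose free
generators $y_{ij}(x)$ of $F$ lifting the basis $e_{ij}(x)$ of $W$, and define
\[
\varphi\colon F\to1+M_{15}(\mm),\qquad y_{ij}(x)\mapsto1+xE_{ij}.
\]
Let $\mu\colon W\to M_{15}(\widehat A)$ be the linear map
$e_{ij}(x)\mapsto xE_{ij}$. For $f,f'\in F$ with classes $\bar f,\bar f'\in W$
we have
\begin{align*}
\varphi(f)&\equiv1+\mu(\bar f)&&\pmod{\mm^2},\\
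\varphi([f,f'])&\equiv1+\mu(\bar f)\mu(\bar f')-\mu(\bar f')\mu(\bar f)
 &&\pmod{\mm^3},\\
\varphi(f^{p^2})&\equiv1&&\pmod{\mm^3}.
\end{align*}
Every Steinberg pair satisfies $\mu(\xi)\mu(\eta)=\mu(\eta)\mu(\xi)=0$. Hence
$\varphi$ sends all relators to $1$ modulo $\mm^3$, except possibly the $d+1$
relators $\rho_{v_n},\rho_{w_1},\dots,\rho_{w_d}$. These lie in $\Phi(F)$ and
are sent to $1$ modulo $\mm^2$.

Let $B$ be the quotient of $\widehat A$ by the closed ideal generated by the
$225$ entries of $\varphi(\rho)-1$, for all relators $\rho$. Then $\varphi$
induces a homomorphism
\[
\overline\varphi\colon\overline G\to\GL_{15}(B).
\]
For $t_0=2/g$ we compute
\[
1-gt_0+225(d+1)t_0^2+675d^2t_0^3\le-1+\frac{3.1\cdot10^7}{g}<0 .
\]
So \eqref{eq:diverge} holds for $B$.

It remains to see that $\overline\varphi$ has infinite image. It maps
$\gamma_k(\overline G)$ into $1+M_{15}(\mm^kB)$. For distinct $i,q,j$ one has
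$[1+uE_{iq},1+vE_{qj}]=1+uvE_{ij}$. By induction,
$\overline\varphi(\gamma_k(\overline G))$ contains $1+wE_{ij}$ for every
admissible triple with $|w|=k$. Taking the $(i,j)$ entry for one such pair
therefore defines a surjective homomorphism
\begin{equation}\label{eq:surj}
\gr_k\overline G\twoheadrightarrow\mm^kB/\mm^{k+1}B .
\end{equation}
By \eqref{eq:diverge} the target is nonzero for infinitely many $k$. Hence
$\overline G$ is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $S$ as in Theorem~\ref{thm:infinite}. Then $G$ is infinite and of Steinberg
type. Parts (b) and (c) follow from Proposition~\ref{prop:open} and
Theorem~\ref{thm:notGS}. In (d) we have $a=1$, so Proposition~\ref{prop:uFM}
applies.
\end{proof}

\subsection{Class field towers}\label{ssec:towers}
\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
Let $K_0$ be a layer of degree greater than $10^{20}$ in the cyclotomic
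$\ZZ_p$-extension of $\QQ$. It is totally real, and $h_p(K_0)=1$ by a theorem of
Iwasawa \cite[Thm.~10.4]{Wa}. Apply Theorem~\ref{thm:infinite} to $K_0$ and
$T=\emptyset$, and write $\overline G=\Gal(M/K_0)$. This group is infinite and
of Steinberg type. The field $M$ is the maximal pro-$p$ extension of $K_0$ which
is unramified outside $S$ and has ramification indices dividing $p^2$.

The inertia groups in $\overline G$ are finite and form finitely many conjugacy
classes. So some open normal subgroup $H_0$ meets all of them trivially. Let $K$
be its fixed field. Then $K$ is totally real and $M/K$ is unramified.
Conversely, the $p$-class field tower of $K$ is a Galois pro-$p$ extension of
$K_0$ with the same ramification indices as $K/K_0$, so it lies in $M$. Hence
$G_{K,\emptyset}=H_0$.

For a finite extension $L$ of $K$ in $M$, class field theory gives
$h_p(L)=|\Gal(M/L)^{\rm ab}|$. Theorem~\ref{thm:A} now follows from
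Proposition~\ref{prop:open} and Theorem~\ref{thm:notGS}. All groups in
Theorem~\ref{thm:C} are open in groups of Steinberg type, so that theorem
follows from Proposition~\ref{prop:trees}.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $G$ be any infinite finitely generated pro-$p$ group with finite
abelianization, and put $m_k=\log_p[G:\gamma_k(G)]$. Since
$\gamma_k/\gamma_{2k}$ is abelian,
\[
\log_p|\gamma_k(G)^{\rm ab}|\ge m_{2k}-m_k .
\]
As $m_k\ge k-1$, the right side exceeds $(1-\varepsilon)m_k$ infinitely often.
This is the lower bound stated in the introduction. For $G=\overline G$,
\eqref{eq:diverge} and \eqref{eq:surj} show that
$g/2\le\limsup m_k^{1/k}\le d$. Then the right side exceeds
$m_k^{2-\varepsilon}$ infinitely often. So the exponent $2$ is exact for our
towers.
\end{rem}

\begin{quest}
Is there an infinite $p$-class field tower with
$\log h_p(L)=O(\log^\theta[L:\QQ])$ for some $\theta<2$?
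\end{quest}

\begin{quest}
Does the Virtual Golod--Shafarevich Conjecture hold for $G_{\QQ,S}$? For odd $p$
only the case $|S|\le3$ is in question, and this includes the groups studied in
\cite{Fe}.
\end{quest}

\appendix
\section{Proof of Proposition~\ref{prop:GS}}\label{sec:app}
Suppose that $G$ satisfies the hypothesis and has a presentation as in
Definition~\ref{defn:GS}. Let $G_k$ be the image in $G$ of
$\{f:\omega(f)\ge k\}$, and put $G_\infty=1$. Then
$\mathfrak g=\bigoplus_jG_j/G_{j+1}$ is a restricted Lie algebra. Put
\[
c_j=\dim\mathfrak g_j,\qquad m_k=\log_p[G:G_k]=\sum_{j<k}c_j\le(d+1)^k .
\]
For $1\le k\le\infty$, give $\Lambda_k=\FF_p[\![G/G_k]\!]$ the filtration induced
from the Magnus algebra. By the weighted Jennings--Quillen theorem
\cite[Prop.~2.3 and its proof]{Er}, $\gr\Lambda_k$ is the restricted enveloping
algebra of $\mathfrak g/\mathfrak g_{\ge k}$. Its Hilbert series is
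\[
B_k(t)=\prod_{j<k}\big(1+t^j+\dots+t^{(p-1)j}\big)^{c_j}.
\]

Fox derivatives give a filtered complex of left modules
\[
\bigoplus_{\rho\in\mathcal R}\Lambda_k\,\rho\xrightarrow{\ \partial_2\ }
\bigoplus_{i}\Lambda_k\,x_i\xrightarrow{\ \partial_1\ }\Lambda_k
\longrightarrow\FF_p\longrightarrow0,
\]
where each basis element has degree equal to its weight. For $k=\infty$ the
first sum is completed. We have
$\ker\partial_1/\operatorname{im}\partial_2=H_1(G_k,\FF_p)$.

Divide this complex by its elements of degree greater than $\nu$. For every
$s\ge1$, the map $\partial_1$ sends the elements of degree at least $s$ onto
those of $\Lambda_k$. So the truncated complex is exact at its last two terms,
and its cycles in the second term lift to $\ker\partial_1$. Let $\kappa_\nu^k$
and $h_\nu^k$ be the dimensions of its homology at the first and second term.
Then $h_\nu^k\le d(G_k)$, and taking Euler characteristics gives
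\begin{equation}\label{eq:Euler}
\frac{P(t)B_k(t)}{1-t}=\sum_{\nu\ge0}\big(1+\kappa_\nu^k-h_\nu^k\big)t^\nu .
\end{equation}

\smallskip
\emph{Case 1: $P(t_0)<0$, or $\kappa_\nu^\infty\ne0$ for some $\nu$.}
We claim that there is a continuous function $Q$ on $(0,t_0]$ with $Q(t_0)<0$
such that
\begin{equation}\label{eq:Q}
Q(t)B_k(t)\ge\frac{1-d(G_k)}{1-t}
\end{equation}
for all large $k\le\infty$ and all $t\in(0,t_0]$ at which $B_k(t)$ converges. If
$P(t_0)<0$, we take $Q(t)=P(t)/(1-t)$.

Otherwise there is an element $z$ of the first term for $k=\infty$, of some
finite degree $s$, such that $\partial_2z$ has degree greater than $s$. Let
$\bar z$ be its initial form and let $k>s$. The multiples of $\bar z$ of degree
$\nu$ are cycles in the $\nu$-th truncated complex. The coordinates of $\bar z$
have degree at most $s$. By the Poincar\'e--Birkhoff--Witt theorem, $\bar z$
therefore generates a free module over the restricted enveloping algebra of
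$\mathfrak g_{>s}/\mathfrak g_{\ge k}$. Hence
\[
\sum_\nu\kappa_\nu^kt^\nu\ge t^sB_k(t)/B_{s+1}(t),
\]
and we take $Q(t)=P(t)/(1-t)-t^s/B_{s+1}(t)$. This proves the claim.

For finite $k$, \eqref{eq:Q} and the hypothesis give
$B_k(t_0)=O((m_k+1)^2)$. Taking logarithms, we get
$\sum_{j<k}c_jt_0^j=O(k)$. So $B_\infty(t)$ converges for all $t<t_0$. Now
\eqref{eq:Q} with $k=\infty$ gives $Q(t)>0$ for all $t<t_0$. This contradicts
$Q(t_0)<0$.

\smallskip
\emph{Case 2: $P$ is a polynomial, $P(t_0)=0$, and all $\kappa_\nu^\infty$
vanish.}
By \eqref{eq:Euler}, $B_\infty=1/P$. Let $\theta\le t_0$ be the smallest modulus
of a zero of $P$. It is the radius of convergence of $B_\infty$, and
$B_\infty(\theta)=\infty$ because the coefficients are nonnegative. Comparing
coefficients of $t^\nu$ in $tB_\infty'/B_\infty=-tP'/P$ gives
\[
\sum_{j\mid\nu}jc_j-\sum_{pj\mid\nu}pjc_j=O(\theta^{-\nu}).
\]
Since $c_j$ is at most the $j$-th coefficient of $B_\infty$, we have
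$c_j=O(\theta^{-3j/2})$. So the terms with $j\le\nu/2$ contribute
$O(\theta^{-\nu})$. Thus $c_\nu=O(\theta^{-\nu}/\nu)$ and
$m_k=O(\theta^{-k}/k)$. The group $G_k/G_{2k}$ is elementary abelian, so the
hypothesis gives
\[
m_{2k}\le m_k+d(G_k)=O(\theta^{-2k}/k^2).
\]
Hence $c_\nu=O(\theta^{-\nu}/\nu^2)$, and the product $B_\infty(\theta)$
converges. This is a contradiction. \qed

\end{document}
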